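\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{\indent\sc Remark}
\numberwithin{equation}{section}
\def\C{{\bf C}}
\def\R{{\bf R}}
\def\D{{\bf D}}
\def\p{\partial}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Hamiltonian-minimal Lagrangian graphs]{The Bernstein problem for Hamiltonian-minimal Lagrangian graphs in complex Euclidean plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an entire function of two real variables whose gradient graph is Hamiltonian-minimal in $\C^2$ is harmonic or a quadratic polynomial. Nothing is assumed about its growth, its Hessian or its Lagrangian angle. More generally, every complete Hamiltonian-minimal Lagrangian graph over a simply connected plane domain is minimal. Both results follow from an interior curvature estimate whose constant depends only on the value of the Lagrangian angle at the point considered. We also show, by means of a cubic polynomial, that entire Hamiltonian-minimal graphs in $\C^n$ need not be minimal when $n\ge 4$.
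\end{abstract}

\maketitle

\section{Introduction}

A Lagrangian submanifold of $\C^n$ is called {\em Hamiltonian-minimal}, or Hamiltonian stationary, if its volume is critical under all compactly supported Hamiltonian deformations. The notion is due to Oh \cite{O}, and it is equivalent to the harmonicity of the Lagrangian angle map $\beta$. Minimal Lagrangian submanifolds are those for which $\beta$ is constant. In $\C^2$ there are many Hamiltonian-minimal surfaces which are not minimal. Tori of this kind were found in \cite{CU} and classified in \cite{HR}, and Castro and Chen \cite{CC} obtained explicit families from pairs of Legendre curves in the $3$-sphere and in the anti de Sitter $3$-space. Such surfaces also arise in the work of Schoen and Wolfson \cite{SW} on minimizing area among Lagrangian surfaces.

Up to a unitary motion, every Lagrangian submanifold is locally the graph $\{x+iDu(x)\}$ of the gradient of a function $u$. The graph is Hamiltonian-minimal exactly when $u$ solves the fourth order equation
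\begin{equation}\label{eq}
\sum_{j,k=1}^n\frac{\p}{\p x_j}\Big(\sqrt{\det g}\;g^{jk}\frac{\p\beta}{\p x_k}\Big)=0,
\qquad g=I+(D^2u)^2,\quad \beta=\sum_{j=1}^n\arctan\mu_j,
\end{equation}
where $\mu_1,\dots,\mu_n$ are the eigenvalues of $D^2u$. The {\em Bernstein problem} for \eqref{eq} asks whether a solution defined on all of $\R^n$ must have a minimal graph. For $n=2$, the entire minimal Lagrangian graphs are known: $u$ is harmonic or quadratic, by the theorems of J\"orgens \cite{Jo} and Fu \cite{F}.

The closest earlier result is due to Warren \cite{W1}. He proved that the gradient graph of an entire semiconvex function carries no nonconstant bounded harmonic function. He deduced that an entire solution of \eqref{eq} is quadratic if $\inf|\beta|>(n-2)\pi/2$, which for $n=2$ means that $\beta$ stays away from zero. Mese \cite{M} proved minimality for complete oriented Lagrangian stationary surfaces with quadratic area growth, one end and finite topology. Radial solutions were studied by Chen and Warren \cite{CW1}, and Ding \cite{D} has recently obtained rigidity theorems for graphs under additional conditions. To our knowledge, the problem without extra hypotheses has remained open even for $n=2$. Since $\beta$ is bounded and harmonic, it is constant if the graph is conformally a plane. The difficulty is that, once $\beta$ approaches zero or changes sign, $u$ need not be semiconvex or semiconcave, and there is no evident control of the conformal type or of the area growth.

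In this article we solve the problem in dimension two:
\begin{quote}
{\em Every solution of \eqref{eq} on $\R^2$ is harmonic or a quadratic polynomial.}
\end{quote}
This is a counterpart, for Hamiltonian-minimal surfaces, of Bernstein's theorem on minimal graphs and of the theorem of Trudinger and Wang \cite{TW} on affine maximal graphs. As in the proof of Bernstein's theorem by Heinz \cite{H}, it comes from a local estimate. There are absolute constants $C$ and $N$ such that the second fundamental form $\sigma$ of any solution on a disc of radius $R$ satisfies
\begin{equation}\label{intro-est}
|\beta|^N\,|\sigma|\le C/R\qquad\text{at the center of the disc.}
\end{equation}

In Section 2 we write Lagrangian graphs in the spinor form of H\'elein and Romon \cite{HR}. Where $\beta\neq0$, the projection of the graph onto its domain is then a univalent solution of a linear elliptic equation.

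In Section 3 we prove a distortion theorem for such solutions (Theorem \ref{T:dist}). It extends the coefficient bound of Clunie and Sheil-Small \cite{CS} for univalent harmonic maps. The proof combines Zalcman's rescaling method \cite{Z} with a topological lemma, and it needs no lower bound on the Jacobian.

Section 4 contains the proof of \eqref{intro-est}, with $R$ measured intrinsically (Theorem \ref{T:est}). We work in the hyperbolic metric of a nodal domain of $\beta$ and construct a barrier there.

The last section gives the applications. We prove the Bernstein theorem for all complete graphs over simply connected domains (Theorem \ref{T:B}) and a universal H\"older estimate for the Lagrangian angle (Corollary \ref{C:H}). Finally we show that the Bernstein property fails in every dimension $n\ge4$ (Theorem \ref{T:4}). We do not settle the case $n=3$.

\section{A spinor representation of Lagrangian graphs}

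Let $u$ be a smooth real function on a domain $\Omega\subset\R^2$, and let $\Sigma\subset\C^2$ be the image of $\phi(x)=x+iDu(x)$. We call $\Sigma$ a {\em Lagrangian graph} over $\Omega$, and we orient it by the coordinates $x_1,x_2$. Its induced metric $g$ and its Lagrangian angle $\beta$ are given by \eqref{eq}. In particular,
\[
-\pi<\beta<\pi .
\]
The mean curvature vector $H=\frac12\,{\rm trace}\,\sigma$ satisfies $2H=J\nabla^g\beta$, and $\Sigma$ is Hamiltonian-minimal if and only if $\beta$ is harmonic on $(\Sigma,g)$; see \cite{O,SW}.

We shall use two symmetries. Replacing $u$ by $-u$ changes the sign of $\beta$ and preserves $g$ and $|\sigma|$. Replacing $u(x)$ by $R^{-2}u(Rx)$ dilates $\Sigma$ by the factor $1/R$ and preserves $\beta$.

Put
\[
X=x_1+ix_2,\qquad Y=u_{x_1}+iu_{x_2},\qquad b=\beta/2 .
\]
The pair $(X,Y)$ is the immersion $\phi$ written in other orthonormal coordinates of $\R^4$. The letter $D$ will denote derivatives in the coordinate in use, and $C$ a positive absolute constant which may change from line to line.

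The following is a version of the representation in \cite{HR}, adapted to graphs.

\begin{proposition}\label{P:rep}
Let $w$ be a positively oriented conformal coordinate on $\Sigma$, with $g=\lambda^2|dw|^2$. There are smooth complex functions $s$ and $r$ such that
\begin{equation}\label{rep}
dX=s\cos b\,dw-r\sin b\,d\bar w,\qquad dY=s\sin b\,dw+r\cos b\,d\bar w .
\end{equation}
The form $s\,dw$ does not depend on $w$, and
\begin{gather}
\lambda^2=|s|^2+|r|^2,\qquad |r\sin b|<|s|\cos b,\label{metric}\\
s_{\bar w}=-b_w\,r,\qquad r_w=b_{\bar w}\,s,\label{dirac}\\
|\sigma|\le C\lambda^{-2}\big(|Ds|+|Dr|+\lambda|Db|\big).\label{sff}
\end{gather}
In particular $s$ has no zeros. Where $\beta>0$, we also have
\begin{equation}\label{Xeq}
X_{w\bar w}=(\log\cos b)_{\bar w}\,X_w+(\log\sin b)_w\,X_{\bar w}.
\end{equation}
\end{proposition}

\begin{proof}
Consider the globally defined $1$-forms
\[
\vartheta=\cos b\,dX+\sin b\,dY,\qquad \vartheta'=-\sin b\,dX+\cos b\,dY .
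\]
A rotation of $\R^2$ multiplies $X$, $Y$, $\vartheta$ and $\vartheta'$ by the same unimodular constant. So, at a given point, we may assume that $D^2u$ is diagonal. Write $\theta_j=\arctan\mu_j$, so that $\theta_1=b+c$ and $\theta_2=b-c$ for some real $c$. The forms $e^j=dx_j/\cos\theta_j$ make a positive orthonormal coframe at that point, and $du_{x_j}=\sin\theta_j\,e^j$. With $e=e^1+ie^2$ we find
\[
dX=\cos b\cos c\;e-\sin b\sin c\;\bar e,\qquad dY=\sin b\cos c\;e+\cos b\sin c\;\bar e .
\]
Hence $\vartheta=\cos c\;e$ and $\vartheta'=\sin c\;\bar e$. The form $e$ is a multiple of $dw$ by a factor of modulus $\lambda$. Therefore $\vartheta=s\,dw$ and $\vartheta'=r\,d\bar w$ with $|s|^2+|r|^2=\lambda^2$, which gives \eqref{rep}.

The inequality in \eqref{metric} says that the Jacobian $|X_w|^2-|X_{\bar w}|^2$ of $X$ is positive. The identities $d\vartheta=db\wedge\vartheta'$ and $d\vartheta'=-db\wedge\vartheta$ are \eqref{dirac}. Since $\sigma$ is the normal part of the second derivative of $(X,Y)$, differentiation of \eqref{rep} gives \eqref{sff}. Finally,
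\[
X_{w\bar w}=(s\cos b)_{\bar w}=-b_{\bar w}\,s\sin b-b_w\,r\cos b,
\]
and this is \eqref{Xeq}.
\end{proof}

\section{Distortion of univalent solutions}

We say that a smooth map $X$ from a plane domain to $\C$ is {\em univalent} if it is injective and $|X_w|>|X_{\bar w}|$ everywhere. We denote the unit disc by $\D$, and we put
\[
|D^2X|=|X_{ww}|+2|X_{w\bar w}|+|X_{\bar w\bar w}| .
\]

A limit of univalent maps may have its image in a line. The next lemma restricts such limits, and it uses only the convergence of one component.

\begin{lemma}\label{L:top}
There is no sequence of univalent maps $X_k$, defined on discs exhausting $\C$, such that $\re X_k\to\re e^w$ in $C^1$ on compact sets.
\end{lemma}

\begin{proof}
Suppose there is one. The maps $\Phi_k=\re X_k+i\im e^w$ converge to $e^w$ in $C^1$ on compact sets. Using the principal branch of the logarithm, put
\[
\Psi_k(w)=w+\log\big(e^{-w}\Phi_k(w)\big).
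\]
On any fixed closed disc, $\Psi_k$ is defined for large $k$ and converges to the identity in $C^1$. Moreover $e^{\Psi_k}=\Phi_k$.

Let $\gamma:[0,7]\to\C$ run counterclockwise along the boundary of the square with vertices $\pm1\pm i$, starting at $-1-i$ and covering one side in each unit of time. A continuous logarithm $c$ of $\gamma$ is a simple arc, because its imaginary part is strictly increasing. Choose a closed disc containing $c$ in its interior. Fix $k$ so large that $\Psi_k$ is an orientation preserving embedding of this disc whose image contains $c$. Then $c_k=\Psi_k^{-1}\circ c$ is a simple arc and $\Phi_k\circ c_k=\gamma$. Since $X_k$ is injective, $\Gamma=X_k\circ c_k$ is a simple arc too, and $\re\Gamma=\re\gamma$.

Near $c_k$, the maps $X_k$ and $\Phi_k$ have positive Jacobians and the same real part. Thus each local branch of $X_k\circ\Phi_k^{-1}$ has the form $(\xi,\eta)\mapsto(\xi,V(\xi,\eta))$ with $V_\eta>0$. It follows that $\Gamma$ moves straight up on $[1,2]$ and on $[5,6]$, and straight down on $[3,4]$.

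On the intervals $[0,1]$, $[2,3]$, $[4,5]$ and $[6,7]$, the arc $\Gamma$ traces the graphs of continuous functions $f_1,f_2,f_3,f_4$ on $[-1,1]$. These graphs are disjoint, so an inequality between two of the functions at one point holds everywhere. The three vertical pieces give
\[
f_1<f_2,\qquad f_3<f_2,\qquad f_3<f_4 .
\]
The segments
\[
\Gamma([1,2])=\{1\}\times[f_1(1),f_2(1)],\qquad \Gamma([5,6])=\{1\}\times[f_3(1),f_4(1)]
\]
are disjoint, and $f_3(1)<f_2(1)$. Hence $f_4(1)<f_1(1)<f_2(1)$, and so $f_3<f_4<f_2$. But then $\Gamma(7)=(-1,f_4(-1))$ lies on
\[
\Gamma([3,4])=\{-1\}\times[f_3(-1),f_2(-1)],
\]
which is impossible for a simple arc.
\end{proof}

\begin{theorem}\label{T:dist}
For each $M>0$ there is a constant $C(M)$ with the following property. Let $X:\D\to\C$ be a univalent solution of
\[
X_{w\bar w}=PX_w+QX_{\bar w},
\]
where the complex functions $P$ and $Q$ have $C^1$ norms at most $M$ on $\{|w|\le1/2\}$. Then $|D^2X(0)|\le C(M)\,|X_w(0)|$.
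\end{theorem}

\begin{proof}
Otherwise there are solutions $X_k$, with the same $M$, such that the functions $q_k=|D^2X_k|/|\p_wX_k|$ satisfy $q_k(0)\to\infty$. Let $N_k$ be the maximum of $(1/2-|w|)q_k(w)$ on $\{|w|\le1/2\}$, attained at $w_k$, and let $\rho_k=1/q_k(w_k)$. Then $N_k\to\infty$ and $\rho_k=(1/2-|w_k|)/N_k\to0$. For $|\zeta|\le N_k/2$ define
\[
Z_k(\zeta)=\frac{X_k(w_k+\rho_k\zeta)-X_k(w_k)}{\rho_k\,\p_wX_k(w_k)} .
\]
These maps are univalent. On their domains $1/2-|w_k+\rho_k\zeta|\ge(1/2-|w_k|)/2$, so the choice of $w_k$ gives
\begin{equation}\label{resc}
Z_k(0)=0,\quad \p_\zeta Z_k(0)=1,\quad |D^2Z_k(0)|=1,\quad |D^2Z_k|\le2|\p_\zeta Z_k| .
\end{equation}
Integrating the last inequality along rays, we obtain
\[
e^{-2|\zeta|}\le|\p_\zeta Z_k|\le e^{2|\zeta|} .
\]
Since $|\p_{\bar\zeta}Z_k|<|\p_\zeta Z_k|$, the maps $Z_k$ are locally bounded in $C^2$. They solve equations of the same form as before, with coefficients tending to zero in $C^1$. By the interior Schauder estimates for the Laplacian, a subsequence converges in $C^2$ on compact sets to a harmonic map $Z:\C\to\C$, which again satisfies \eqref{resc}.

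The function $Z_\zeta$ is entire and has no zeros, and its logarithmic derivative is bounded. By Liouville's theorem, $Z_\zeta=e^{\kappa\zeta}$ for some $\kappa\in\C$. The quotient $\overline{Z_{\bar\zeta}}/Z_\zeta$ is also entire and bounded, so it is a constant $a$. Since $D^2Z(0)\ne0$, we have $\kappa\ne0$. Therefore
\[
Z=E+\overline{aE}+z_0,\qquad E=e^{\kappa\zeta}/\kappa,
\]
for some $z_0\in\C$. Choose $\theta\in\R$ with $\nu=e^{i\theta}+ae^{-i\theta}\neq0$. Then
\[
\re\big(e^{i\theta}(Z-z_0)\big)=\re(\nu E)=\re e^{\omega},\qquad \omega=\kappa\zeta+\log(\nu/\kappa).
\]
As functions of $\omega$, the univalent maps $e^{i\theta}(Z_k-z_0)$ contradict Lemma \ref{L:top}.
\end{proof}

We now apply this theorem to the projection of a Hamiltonian-minimal graph.

\begin{corollary}\label{C:dist}
Let $\Sigma$ be a Hamiltonian-minimal Lagrangian graph. Let $w$ be a positively oriented conformal coordinate which maps an open subset of $\{\beta>0\}$ bijectively onto $\D$. Then, at $w=0$,
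\begin{equation}\label{local}
|D\beta|+|D^2\beta|\le C\beta,\qquad |Ds|\le C|s|,\qquad |r|+|Dr|\le C|s|/\beta .
\end{equation}
\end{corollary}

\begin{proof}
Both $\beta$ and $\pi-\beta$ are positive harmonic functions on $\D$. By Harnack's inequality and the interior derivative estimates, the first and second derivatives of $\log\beta$ and of $\log(\pi-\beta)$ are bounded on $\{|w|\le1/2\}$ by an absolute constant. This gives the first inequality.

The functions $\sin(t/2)/t$ and $\cos(t/2)/(\pi-t)$ are smooth and positive on $[0,\pi]$. Hence the first and second derivatives of $\log\sin b$ and of $\log\cos b$ are also bounded there by an absolute constant. The map $X$ is univalent because $\Sigma$ is a graph. So \eqref{Xeq} and Theorem \ref{T:dist} give, at $w=0$,
\[
|D^2X|\le C|X_w|=C|s|\cos b .
\]
The remaining inequalities follow by differentiating $s=X_w/\cos b$ and $r=-X_{\bar w}/\sin b$, and by using $|X_{\bar w}|<|X_w|$ and $\sin b\ge\beta/\pi$.
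\end{proof}

\section{Curvature estimate for Hamiltonian-minimal graphs}

Corollary \ref{C:dist} controls the curvature at the conformal scale of a nodal domain of $\beta$. We now show that this scale cannot be small at a point which is far from the boundary of $\Sigma$ and where $\beta$ is not small.

\begin{theorem}\label{T:est}
There are absolute constants $C>0$ and $N\ge1$ with the following property. Let $\Sigma\subset\C^2$ be a Hamiltonian-minimal Lagrangian graph over a simply connected domain. If the closed geodesic ball of radius $R$ about $p\in\Sigma$ is compact, then
\[
|\beta(p)|^N\,|\sigma(p)|\le\frac CR .
\]
\end{theorem}

\begin{proof}
By the symmetries of Section 2, we may assume that $R=1$ and $\beta(p)>0$. Let $d$ be the distance from $p$ in $(\Sigma,g)$.

By the uniformization theorem, $\Sigma$ is conformally a disc or a plane. So there is a relatively compact coordinate disc $\Sigma'\subset\Sigma$ which contains the compact set $\{d\le1\}$. Let $U$ be the component of $\{\beta>0\}\cap\Sigma'$ containing $p$. A Jordan curve in $U$ bounds a disc in $\Sigma'$, and $\beta>0$ on that disc by the minimum principle. Thus $U$ is simply connected, and it is conformally equivalent to $\D$.

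Let $g_0$ be the complete conformal metric of curvature $-1$ on $U$. Throughout the proof, $\nabla$, $\Delta$ and the norms of derivatives taken with $\nabla$ refer to $g_0$. For any $q\in U$ there is a positively oriented conformal bijection $w:U\to\D$ with $w(q)=0$, and then $g_0=4|dw|^2/(1-|w|^2)^2$. At $w=0$ the Christoffel symbols of $g_0$ vanish and $\Delta=\p_w\p_{\bar w}$.

\smallskip
{\bf Step 1}: {\em A differential inequality for the conformal factor.}
The functions
\[
\Lambda=\tfrac12\lambda\,(1-|w|^2),\qquad \ell=\log\big(\tfrac12|s|\,(1-|w|^2)\big),\qquad v=\log\beta
\]
do not depend on the choice of $w$, and $g=\Lambda^2g_0$. Applying Corollary \ref{C:dist} at each point of $U$, we get
\begin{equation}\label{bounds}
|\nabla v|+|\nabla^2v|+|\nabla\ell|\le C,\qquad \Lambda\le Ce^{\ell}/\beta\qquad\text{on }U .
\end{equation}
From \eqref{dirac} we compute, at $w=0$,
\[
\Delta\ell=-1+\re\,\p_w\Big(\frac{s_{\bar w}}{s}\Big)
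=-1-\re\Big(b_{ww}\frac rs+b_w\Big(\frac{r_w}{s}-\frac{r s_w}{s^2}\Big)\Big).
\]
By \eqref{local}, the last term is at most $C(|D^2\beta|+|D\beta|)/\beta$ in absolute value. Since $\nabla^2\beta/\beta=\nabla^2v+dv\otimes dv$ and $|\nabla v|\le C$, this is at most $C(|\nabla^2v|+|\nabla v|)$.

We introduce the Doob transform of the Laplacian by the positive harmonic function $\beta$:
\[
Lf=\beta^{-1}\Delta(\beta f)=\Delta f+2\langle\nabla v,\nabla f\rangle .
\]
Using $|\nabla\ell|\le C$, we conclude that there is an absolute constant $C_1\ge1$ with
\begin{equation}\label{Lell}
L\ell\le-1+C_1\big(|\nabla^2v|+|\nabla v|\big)\le-\tfrac12+C_1^2\big(|\nabla^2v|^2+|\nabla v|^2\big).
\end{equation}

\smallskip
{\bf Step 2}: {\em A strict supersolution.}
Because $\beta$ is harmonic, $\Delta v=-|\nabla v|^2$, and therefore $Lv=|\nabla v|^2$. Bochner's formula in curvature $-1$ reads
\[
\tfrac12\Delta|\nabla v|^2=|\nabla^2v|^2-\big\langle\nabla v,\nabla|\nabla v|^2\big\rangle-|\nabla v|^2 ,
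\]
that is, $L|\nabla v|^2=2|\nabla^2v|^2-2|\nabla v|^2$. Hence
\begin{equation}\label{boch}
L\big(|\nabla v|^2+4v\big)=2|\nabla^2v|^2+2|\nabla v|^2 .
\end{equation}
Put $A=C_1^2/2$ and
\[
\psi=\ell-A\big(|\nabla v|^2+4v\big).
\]
From \eqref{bounds}, \eqref{Lell} and \eqref{boch} we obtain
\[
L\psi\le-\tfrac12,\qquad |\nabla\psi|\le C_2,
\]
where $C_2\ge1$ is an absolute constant. Let $\varepsilon=1/(4C_2^2)$ and $m=e^{\varepsilon\psi}$. Then
\begin{equation}\label{Lm}
Lm=\varepsilon m\big(L\psi+\varepsilon|\nabla\psi|^2\big)\le-\frac{\varepsilon}{4}\,m .
\end{equation}
Since $|\nabla v|\le C$, $4A\ge1$ and $\beta<\pi$, we also have
\begin{equation}\label{comp}
C^{-1}\Lambda\le e^{\psi}\le e^{\ell}\beta^{-4A}.
\end{equation}

\smallskip
{\bf Step 3}: {\em Smoothing the distance.}
Choose a smooth function $k\ge0$ on $[0,\infty)$, constant near $0$ and zero on $[1,\infty)$. Normalize it so that the kernel $K(q,q')=k(\dist_{g_0}(q,q'))$ has integral one in $q'$ with respect to the area element $dA_0$ of $g_0$. By the homogeneity of the hyperbolic plane, one normalization serves for all $q$. Define the smooth function
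\[
\tilde d(q)=\int_UK(q,q')\,d(q')\,dA_0(q') .
\]
By \eqref{comp} and $|\nabla\psi|\le C_2$, we have $\Lambda\le Ce^{\psi(q)}$ on the unit $g_0$-ball about $q$. So $|d(q')-d(q)|\le Ce^{\psi(q)}$ on that ball. The derivatives of $K$ in $q$ have integral zero in $q'$, and we deduce that
\[
|\tilde d-d|+|\nabla\tilde d|+|\Delta\tilde d|\le Ce^{\psi}.
\]
Where $m\le1$ we have $e^\psi=m^{1/\varepsilon}\le m$. Thus there is an absolute constant $C_3$ such that
\begin{equation}\label{dtilde}
|\tilde d-d|+|L\tilde d|\le C_3\,m\qquad\text{on }\{m\le1\}.
\end{equation}

\smallskip
{\bf Step 4}: {\em The maximum principle.}
Let $C_4=1+4C_3/\varepsilon$ and $F=\tilde d+C_4m$. By \eqref{Lm} and \eqref{dtilde},
\begin{equation}\label{F}
LF\le0\quad\text{and}\quad F\ge d+m\qquad\text{on }\{m\le1\}.
\end{equation}
Consider the open set
\[
W=\{q\in U;\ d(q)<1,\ m(q)<1\},
\]
which is relatively compact in $\Sigma'$, and the function $G=\beta(1-F)$. On $W$ we have $\Delta G=-\beta LF\ge0$ and $G\le\beta$.

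Let $q$ be a boundary point of $W$ in $\Sigma'$. If $q\in U$, then $d(q)=1$ or $m(q)=1$, so $G(q)\le0$ by \eqref{F}. If $q\notin U$, then $\beta(q)=0$, so the upper limit of $G$ at $q$ from within $W$ is at most zero. The maximum principle now gives $G\le0$ on $W$.

If $p\in W$, it follows from this and \eqref{dtilde} that
\[
1\le F(p)\le(C_3+C_4)\,m(p).
\]
If $p\notin W$, then $m(p)\ge1$. In both cases $m(p)\ge1/C$, and \eqref{comp} yields
\[
e^{\ell(p)}\ge\beta(p)^{4A}/C .
\]

Finally, take the coordinate $w$ with $w(p)=0$, so that $\lambda(0)\ge|s(0)|=2e^{\ell(p)}$. By \eqref{sff} and \eqref{local},
\[
|\sigma(p)|\le\frac{C}{\beta(p)\,|s(0)|}\le\frac{C}{\beta(p)^{4A+1}} .
\]
This proves the theorem with $N=4A+1$.
\end{proof}

\begin{remark}
Since $g\ge I$, a solution on a Euclidean disc of radius $R$ has compact geodesic balls of every radius less than $R$ about the center. So Theorem \ref{T:est} contains \eqref{intro-est}.

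The factor involving $\beta$ cannot be omitted. The harmonic function $u=k\re(x_1+ix_2)^3/6$ has $\beta\equiv0$ and $|\sigma(0)|=2|k|$. The order $1/R$ is attained by the product of a line and a half circle of radius $R$. Our constants are not explicit, because Theorem \ref{T:dist} is proved by compactness, and we do not know the best exponent $N$.
\end{remark}

\section{Applications}

\subsection{The Bernstein theorem}

The main consequence of the curvature estimate is the following.

\begin{theorem}\label{T:B}
Let $\Sigma\subset\C^2$ be a complete Hamiltonian-minimal Lagrangian graph over a simply connected domain $\Omega\subset\R^2$, with potential $u$. Then either $u$ is harmonic, or $\Omega=\R^2$ and $u$ is a quadratic polynomial. In both cases $\Sigma$ is minimal.

In particular, the smooth solutions of \eqref{eq} on $\R^2$ are exactly the harmonic functions and the quadratic polynomials.
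\end{theorem}

\begin{proof}
If $\beta\equiv0$, then $\mu_1=-\mu_2$ and $u$ is harmonic. Otherwise, let $V$ be a component of $\{\beta\ne0\}$. All closed geodesic balls of $\Sigma$ are compact, so letting $R\to\infty$ in Theorem \ref{T:est} shows that $\sigma=0$ on $V$. Then $\beta$ is a nonzero constant on $V$. Hence $V$ is closed as well as open, and $V=\Sigma$. Thus $\Sigma$ is complete and totally geodesic, so it is a plane.

A graph over $\R^2$ is complete because $g\ge I$. Conversely, harmonic functions and quadratic polynomials have constant $\beta$, and so they solve \eqref{eq}.
\end{proof}

\begin{remark}
Chen and Warren \cite{CW2} proved that a Lagrangian submanifold of $\C^n$ of class $C^1$ which is Hamiltonian stationary in the weak sense is real analytic. So Theorem \ref{T:B} also holds for weak solutions $u$ of class $C^2$.
\end{remark}

\subsection{A H\"older estimate for the Lagrangian angle}

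Although the curvature is not controlled where $\beta=0$, the angle itself has a universal modulus of continuity, also across its zero set.

\begin{corollary}\label{C:H}
Under the hypotheses of Theorem \ref{T:est}, any two points $q_1,q_2$ at distance at most $R/4$ from $p$ satisfy
\[
|\beta(q_1)-\beta(q_2)|\le C\Big(\frac{\dist_g(q_1,q_2)}{R}\Big)^{1/(N+1)} .
\]
\end{corollary}

\begin{proof}
A minimizing geodesic from $q_1$ to $q_2$ exists and stays within distance $R/2$ of $p$. At each of its points, Theorem \ref{T:est} applies with radius $R/2$. Since $|\nabla^g\beta|=2|H|\le\sqrt2\,|\sigma|$, the gradient of $|\beta|^N\beta$ has length at most $C/R$ along the geodesic. We integrate and use the inequality
\[
|t_1-t_2|^{N+1}\le2^N\,\big||t_1|^Nt_1-|t_2|^Nt_2\big|,\qquad t_1,t_2\in\R. \qedhere
\]
\end{proof}

\subsection{Non-minimal entire graphs in higher dimensions}

We look for solutions which are quadratic in all variables but one. This ansatz was used for special Lagrangian submanifolds by Joyce \cite{J}, in the form of evolving quadrics, and by Warren \cite{W2}.

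\begin{theorem}\label{T:4}
For every $n\ge4$, the gradient graph over $\R^n$ of the polynomial
\[
u=\tfrac12\,x_4\,(x_1^2+x_2^2+x_3^2)-\tfrac16\,x_4^3
\]
is Hamiltonian-minimal and not minimal. Its Lagrangian angle is $\beta=2\arctan x_4$.
\end{theorem}

\begin{proof}
For $n>4$ the graph is the product of the graph in $\C^4$ with $\R^{n-4}$, so it suffices to take $n=4$. Write $t=x_4$, let $\xi$ be the column vector with entries $x_1,x_2,x_3$, and put $S=1+t^2+|\xi|^2$. Then
\[
D^2u=\begin{pmatrix}tI&\xi\\ \xi^T&-t\end{pmatrix},\qquad
g=\begin{pmatrix}(1+t^2)I+\xi\xi^T&0\\0&S\end{pmatrix}.
\]
The eigenvalues of $D^2u$ are $t$, $t$ and $\pm\sqrt{t^2+|\xi|^2}$, so $\beta=2\arctan t$. Moreover $\sqrt{\det g}=(1+t^2)S$ and $g^{j4}=\delta_{j4}/S$. Therefore
\[
\sum_{k=1}^4\sqrt{\det g}\;g^{jk}\frac{\p\beta}{\p x_k}=2\delta_{j4},
\]
and \eqref{eq} holds. The graph is not minimal because $\beta$ is not constant.
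\end{proof}

\begin{remark}
For $n=1$, equation \eqref{eq} says that the graph has constant curvature, so an entire graph is a line. By Theorems \ref{T:B} and \ref{T:4}, entire Hamiltonian-minimal Lagrangian graphs are therefore always minimal for $n\le2$, and need not be minimal for $n\ge4$. Only the dimension $n=3$ remains undecided.
\end{remark}

\begin{thebibliography}{99}

\bibitem{CC} I. Castro and B.-Y. Chen, Lagrangian surfaces in complex Euclidean plane via spherical and hyperbolic curves, Tohoku Math. J.\ 58 (2006), 565--579.

\bibitem{CU} I. Castro and F. Urbano, Examples of unstable Hamiltonian-minimal Lagrangian tori in $\C^2$, Compositio Math.\ 111 (1998), 1--14.

\bibitem{CW1} J. Chen and M. Warren, Radial solutions of a fourth order Hamiltonian stationary equation, J. Differential Equations 265 (2018), 1576--1595.

\bibitem{CW2} J. Chen and M. Warren, On the regularity of Hamiltonian stationary Lagrangian submanifolds, Adv. Math.\ 343 (2019), 316--352.

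\bibitem{CS} J. Clunie and T. Sheil-Small, Harmonic univalent functions, Ann. Acad. Sci. Fenn. Ser. A I Math.\ 9 (1984), 3--25.

\bibitem{D} Q. Ding, Hamiltonian stationary Lagrangian currents in Ricci-flat K\"ahler manifolds, arXiv:2609.14444.

\bibitem{F} L. Fu, An analogue of Bernstein's theorem, Houston J. Math.\ 24 (1998), 415--419.

\bibitem{H} E. Heinz, \"Uber die L\"osungen der Minimalfl\"achengleichung, Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl.\ (1952), 51--56.

\bibitem{HR} F. H\'elein and P. Romon, Weierstrass representation of Lagrangian surfaces in four-dimensional space using spinors and quaternions, Comment. Math. Helv.\ 75 (2000), 668--680.

\bibitem{Jo} K. J\"orgens, \"Uber die L\"osungen der Differentialgleichung $rt-s^2=1$, Math. Ann.\ 127 (1954), 130--134.

\bibitem{J} D. Joyce, Constructing special Lagrangian $m$-folds in $\C^m$ by evolving quadrics, Math. Ann.\ 320 (2001), 757--797.

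\bibitem{M} C. Mese, The Bernstein problem for complete Lagrangian stationary surfaces, Proc. Amer. Math. Soc.\ 129 (2001), 3071--3080.

\bibitem{O} Y.-G. Oh, Volume minimization of Lagrangian submanifolds under Hamiltonian deformations, Math. Z.\ 212 (1993), 175--192.

\bibitem{SW} R. Schoen and J. Wolfson, Minimizing area among Lagrangian surfaces: the mapping problem, J. Differential Geom.\ 58 (2001), 1--86.

\bibitem{TW} N. S. Trudinger and X.-J. Wang, The Bernstein problem for affine maximal hypersurfaces, Invent. Math.\ 140 (2000), 399--422.

\bibitem{W1} M. Warren, A Liouville property for gradient graphs and a Bernstein problem for Hamiltonian stationary equations, Manuscripta Math.\ 150 (2016), 151--157.

\bibitem{W2} M. Warren, Nonpolynomial entire solutions to $\sigma_k$ equations, Comm. Partial Differential Equations 41 (2016), 848--853.

\bibitem{Z} L. Zalcman, A heuristic principle in complex function theory, Amer. Math. Monthly 82 (1975), 813--817.

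\end{thebibliography}

\end{document}
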